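\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,left=30mm,top=30mm,right=30mm,bottom=30mm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\B}{\mathbb B}
\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathbb T}
\newcommand{\cT}{\mathcal T}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\dens}{\operatorname{dens}}
\newcommand{\df}[2]{\langle #1,#2\rangle}

\title{Density measures and the Grothendieck property\\ in several variables}
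\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show for $n\ge2$ that the Sobolev spaces $W^{l,\infty}(\Omega)$, $l\ge 1$, on
open sets $\Omega\subset\R^n$ and the spaces $H^\infty$ on the ball and on the
polydisc in $\C^n$ have $c_0$ as a quotient. Thus they are not Grothendieck
spaces, in contrast to the theorems of Grothendieck and Bourgain for one
variable. The same method shows that the Lipschitz functions on a real Banach
space $E$ form a Grothendieck space if and only if $\dim E\le1$, which solves
a problem of Gonz\'alez \& Kania. The quotient maps are built from Fourier
coefficients along null sets, written with density measures in the Sobolev case, and
from a 0-1 measure on a tree that has a recurrence property.
\end{abstract}

\section{Introduction}
\label{int}

We consider sequences of functionals on spaces of Lipschitz functions and of
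bounded holomorphic functions. A Banach space $X$ is a
{\it Grothendieck space} if, for sequences in its dual $X^*$,
\begin{equation*}
  \psi_m\to0 \quad\text{weakly}^* \qquad\text{implies}\qquad
  \psi_m\to0 \quad\text{weakly}\,.
\end{equation*}
Grothendieck \cite{groth} proved this for $L^\infty$, where it is a statement
about sequences of finitely additive measures. Differentiation transfers the
result to the space $\Lip_0(\R)$ of Lipschitz functions vanishing at the
origin. A deep theorem of Bourgain \cite{bourgain} gives the same property for
the space $H^\infty(\D)$ of bounded holomorphic functions on the disc, and
Pfitzner \cite{pfitzner} established it for all von Neumann algebras.

It is natural to ask what happens for functions of several variables.
Gonz\'alez \& Kania \cite{gk} pose the problem of determining the Banach spaces
$E$ for which $\Lip_0(E)$ is a Grothendieck space. Bargetz, K\k{a}kol \& Sobota
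\cite{bks} obtained a negative answer for several classes of infinite
dimensional spaces, e.g.\ for those containing a bi-Lipschitz copy of the unit
sphere of $c_0$, but the case $E=\R^2$ remained open. Recently Kania \&
K\k{a}kol \cite{kk} showed that $\Lip_0(M)$ is not isomorphic to $\ell_\infty$
if the separable metric space $M$ contains a bi-Lipschitz copy of the product
of a closed set of positive measure in $\R$ with a Cantor space. This does not
yet decide the Grothendieck property. For holomorphic functions it has been
open, to our knowledge, whether Bourgain's theorem extends to the ball $\B_n$
or to the polydisc $\D^n$. Here a positive answer could be expected from the
ball algebra. It has Pe\l czy\'nski's property~(V) (cf.\ Saccone
\cite{saccone}), and dual spaces with (V) are Grothendieck spaces.

We answer these questions in the negative. More precisely, we construct a
bounded linear operator {\it onto} $c_0$ on each of the following spaces:
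\begin{itemize}
\item[(a)] $W^{l,\infty}(\Omega)$ for $l\ge1$ and any non-empty open
  $\Omega\subset\R^n$, $n\ge2$ (Theorem~\ref{sob}),
\item[(b)] $\Lip_0(M)$ for a class of metric spaces $M$ that includes those
  from \cite{kk} just described (Theorem~\ref{lip}),
\item[(c)] $H^\infty(D)$ for any bounded domain $D\subset\C^n$, $n\ge2$, that
  is balanced or strongly pseudoconvex (Theorem~\ref{hol} and
  Corollary~\ref{spc}).
\end{itemize}
None of these spaces is a Grothendieck space and none has property (V).
Together with the results for one variable we get
\begin{align*}
  \Lip_0(E) \text{ is a Grothendieck space}
     &\quad\Longleftrightarrow\quad \dim E\le1\,,\\
  H^\infty(\B_n) \text{ is a Grothendieck space}
     &\quad\Longleftrightarrow\quad n=1\,,\\
  H^\infty(\D^n) \text{ is a Grothendieck space}
     &\quad\Longleftrightarrow\quad n=1\,.
\end{align*}

In the Sobolev case we use the calculus with density measures developed by Schuricht
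\cite{schuricht}. Such a finitely additive measure has its full mass in each
neighborhood of a given null set, and so an $L^\infty$-function can be
integrated ``along'' that set. For the density measure $\dens_y$ at the segment
$[0,1]\times\{y\}$ and for a Lipschitz function $f$, the mean value theorem of
\cite{schuricht} reads
\begin{equation}\label{int-mv}
  \int\partial_1f\,d\dens_y=f(1,y)-f(0,y)\,.
\end{equation}
The measures $\dens_y$ are mutually singular, whereas the right hand side of
\eqref{int-mv} is continuous in $y$, uniformly for bounded gradients. We
exploit this discrepancy for the Fourier coefficients
\begin{equation*}
  \df{\ph_{k,y}}{f}=\int\sqrt2\,\sin(2\pi kx_1)\,\partial_1f\,d\dens_y\,.
\end{equation*}
A coefficient of low frequency hardly changes if its segment is moved onto a
nearby segment carrying a high frequency. Hence Bessel's inequality applies to
a chain of coefficients on closer and closer segments. On the other hand,
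coefficients whose segments are far apart, compared with their wavelengths,
can be prescribed independently. We arrange countably many coefficients on a
tree such that the first situation occurs along chains and the second on
antichains.

We then pass to weak$^*$ accumulation points, and we
select them by a measure that takes only the values 0 and 1 (both notions also
appear in \cite{schuricht}). The main new step
is the choice of this measure. It makes the resulting sequence of functionals
weak$^*$ null, while any finitely many of them remain independent. We find it
in a minimal left ideal of a semigroup of ultrafilters. This semigroup and the
argument giving minimal ideals are standard tools of Ramsey theory (cf.\
Bergelson, Blass \& Hindman \cite{bbh}, Hindman \& Strauss \cite{hs}). Let us
also mention that finitely additive measures were used earlier by C\'uth,
Kalenda \& Kaplick\'y \cite{ckk} to describe the dual of $\Lip_0(\R^n)$.

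Section~\ref{pl} collects what we need about 0-1 measures, density measures,
and Grothendieck spaces. In Section~\ref{tr} we construct the 0-1 measure on
the tree and derive a general sufficient condition for $c_0$ to be a quotient
of a Banach space. Section~\ref{app} verifies this condition for Sobolev
functions, for Lipschitz functions on metric spaces, and for bounded
holomorphic functions.

\bigskip

{\it Notation.}
We set $\N=\{1,2,\dots\}$ and write $\T$ for the unit circle in $\C$. The open
ball of radius $r$ around $y$ is $B_r(y)$, and $\cL^n$ is Lebesgue measure.
Operators are bounded and linear, and $\df{\cdot}{\cdot}$ is the pairing of
$X^*$ with $X$. The space $W^{l,\infty}(\Omega)$ has the norm
$\max_{|\alpha|\le l}\|\partial^\alpha f\|_\infty$, and its elements are
identified with their continuous representatives. For a metric space $M$ with
a base point, $\Lip_0(M)$ consists of the real Lipschitz functions vanishing at
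that point, normed by the Lipschitz constant. $H^\infty(D)$ carries the
supremum norm, and $(z|w)=\sum_jz_j\overline{w_j}$ for $z,w\in\C^n$.

\section{Preliminaries about measures and Grothendieck spaces}
\label{pl}

Following \cite{schuricht}, a measure is only required to be finitely additive.
A {\it 0-1 measure} on a set $I$ is a measure $\mu$, defined on all subsets of
$I$, with values in $\{0,1\}$ and $\mu(I)=1$. The sets of measure one form an
ultrafilter, and every ultrafilter arises in this way (cf.\
\cite[Section~4]{schuricht}). Hence two sets of measure one always intersect,
and each family with the finite intersection property consists of sets of
measure one for some 0-1 measure. For a bounded scalar function $u$ on $I$, the
integral $\int u\,d\mu$ is the limit along the ultrafilter. It is linear in $u$
and
\begin{equation}\label{pl-int}
  \Big|\int u\,d\mu-a\Big|\le\eps \qquad\text{if}\qquad
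  \mu\big(\{|u-a|\le\eps\}\big)=1\,.
\end{equation}
We fix a 0-1 measure $\vartheta$ on $\N$ that vanishes on finite sets.

Let now $\Omega\subset\R^n$ be open, $n\ge2$, and write points as
$(x_1,y)\in\R\times\R^{n-1}$. Assume that the segment
$S_y:=[0,1]\times\{y\}$ lies in $\Omega$ and let $S_y^j$ be its
$\frac1j$-neighborhood in $\Omega$. The formula
\begin{equation*}
  \int u\,d\dens_y:=\int_\N\Big(\frac1{\cL^n(S_y^j)}\int_{S_y^j}u\,d\cL^n\Big)
  \,d\vartheta(j)\,,\qquad u\in L^\infty(\Omega)\,,
\end{equation*}
defines a positive functional of norm one and, thus, a measure $\dens_y$ that
vanishes on $\cL^n$-null sets. It is an $\cL^n$-density at $S_y$ in the
terminology of \cite{schuricht}. Throughout we use the orthonormal system
\begin{equation*}
  e_k(x_1):=\sqrt2\,\sin(2\pi kx_1)\,,\qquad k\in\N\,,
\end{equation*}
of $L^2(0,1)$, and we also regard the $e_k$ as functions on $\Omega$.

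\begin{proposition}\label{pl-dens}
Let $\Omega$ and $S_y$ be as above and let $u\in L^\infty(\Omega)$.
\begin{itemize}
\item[(1)] If $u$ is continuous near $S_y$, then
  $\int u\,d\dens_y=\int_0^1u(x_1,y)\,dx_1$.
\item[(2)] If $h\in W^{1,\infty}(\Omega)$, then
  $\int\partial_1h\,d\dens_y=h(1,y)-h(0,y)$.
\item[(3)] We have
  $\sum_{k}\big|\int e_ku\,d\dens_y\big|^2\le\|u\|_\infty^2$.
\end{itemize}
\end{proposition}
\noindent
Assertion (2) is a special case of the mean value theorem in
\cite[Section~5.2]{schuricht}. We include the short argument.

\begin{proof}
For large $j$ the cylinder $[0,1]\times B_{1/j}(y)$ lies in $S_y^j$, and the
ratio of the two volumes tends to one. Hence we may average bounded functions
over these cylinders instead. Then (1) follows from uniform continuity. By
Fubini's theorem, the average of $\partial_1h$ over the cylinder equals the
average of $h(1,\cdot)-h(0,\cdot)$ over $B_{1/j}(y)$, which gives (2). By (1),
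the $e_k$ are orthonormal for the positive semidefinite form
$(u,v)\mapsto\int uv\,d\dens_y$. Thus (3) is Bessel's inequality.
\end{proof}

A Banach space $X$ has {\it property} (V) if each operator on $X$ that is not
weakly compact is an isomorphism on some subspace isomorphic to $c_0$. The
following consequences of a quotient $c_0$ are well known (cf.\ \cite{gk}).

\begin{proposition}\label{pl-gr}
Let $Q$ be an operator from a Banach space $X$ onto $c_0$. Then $X$ is not a
Grothendieck space. If $X$ is a dual space, then it also fails property
{\rm(V)}.
\end{proposition}

\begin{proof}
The coordinates $\psi_m\in X^*$ of $Q$ form a weak$^*$ null sequence. They are
the images of the unit vectors under the isomorphic embedding
$Q^*:\ell_1\to X^*$ and, therefore, they have no weakly convergent subsequence.

Let $X$ be a dual space with (V). Since $Q$ is not weakly compact, it is an
isomorphism on a copy $X_0\subset X$ of $c_0$. Sobczyk's theorem gives a
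projection $P$ of $c_0$ onto $QX_0$, and $(Q|_{X_0})^{-1}PQ$ projects $X$ onto
$X_0$. As $X$ is complemented in $X^{**}$, also $X_0$ is complemented in
$X_0^{**}$. But $c_0$ is not complemented in $\ell_\infty$ by Phillips' theorem
(cf.\ \cite[Section~2.5]{ak} for both theorems).
\end{proof}

\section{0-1 measures on a tree}
\label{tr}

Let $\cT$ be the set of non-empty finite subsets of $\N$ and let
\begin{equation*}
  \cT_N:=\{s\in\cT\mid\min s>N\}\,.
\end{equation*}
We call $t$ a {\it tail} of $s\in\cT$, and write $t\preceq s$, if
$t=s\cap[m,\infty)$ for some $m\in s$. The {\it successors} of $s$ are the sets
$\{m\}\cup s$ with $m<\min s$. Notice that a set grows by adding {\it smaller}
numbers. We regard the singletons as the successors of $\emptyset$. A subset of
$\cT$ is an {\it antichain} if none of its elements is a tail of another one.
For $A\subset\cT$ and $s\in\cT$ we set
\begin{equation*}
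  A^s:=\{t\in\cT\mid\min t>\max s\,,\ s\cup t\in A\}\,.
\end{equation*}
Directly from the definition,
\begin{equation}\label{tr-ass}
  (A^s)^t=A^{s\cup t}\qquad\text{if}\quad\min t>\max s\,.
\end{equation}

\subsection{Recurrent measures}

We work with 0-1 measures that concentrate near infinity, i.e.\ with
\begin{equation*}
  \cZ:=\{\mu\text{ 0-1 measure on }\cT\mid\mu(\cT_N)=1\text{ for all }N\in\N\}\,.
\end{equation*}
This set is non-empty, since the $\cT_N$ have the finite intersection property.
It is compact and Hausdorff with respect to setwise convergence, being a closed
subset of a power of $\{0,1\}$. For $\mu,\nu\in\cZ$ we define
\begin{equation}\label{tr-conv}
  (\mu*\nu)(A):=\int\nu(A^s)\,d\mu(s)=\mu\big(\{s\mid\nu(A^s)=1\}\big)\,.
\end{equation}
A measure $\omega\in\cZ$ is called {\it recurrent} if for every $\mu\in\cZ$
there is some $\lambda\in\cZ$ with
\begin{equation*}
  \lambda*(\mu*\omega)=\omega\,.
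\end{equation*}

\begin{proposition}\label{tr-rec}
The operation $*$ turns $\cZ$ into a semigroup, and $\cZ$ contains a recurrent
measure.
\end{proposition}
\noindent
This is the usual construction of a minimal left ideal (cf.\ \cite{bbh},
\cite{hs}). We give the proof in our notation.

\begin{proof}
The map $A\mapsto A^s$ preserves disjoint unions, and so $\mu*\nu$ is additive.
For $s\in\cT_N$ we have $(\cT_N)^s=\cT_{\max s}$. Hence $(\mu*\nu)(\cT_N)=1$ and
$\mu*\nu\in\cZ$. Moreover
\begin{align*}
  \big((\lambda*\mu)*\nu\big)(A)
    &=\int\!\!\int_{\cT_{\max s}}\nu(A^{s\cup t})\,d\mu(t)\,d\lambda(s)\,,\\
  \big(\lambda*(\mu*\nu)\big)(A)
    &=\int\!\!\int_{\cT_{\max s}}\nu\big((A^s)^t\big)\,d\mu(t)\,d\lambda(s)\,,
\end{align*}
and these numbers agree by \eqref{tr-ass}. The last expression in
\eqref{tr-conv} shows that $\mu\mapsto\mu*\nu$ is continuous for fixed $\nu$.

By compactness and Zorn's lemma there is a minimal set $L$ among the non-empty
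compact subsets of $\cZ$ with $\cZ*L\subset L$. For $\nu\in L$, the set
$\cZ*\nu$ is again of this kind and it is contained in $L$. Thus $\cZ*\nu=L$.
If now $\omega\in L$ and $\mu\in\cZ$, then $\nu:=\mu*\omega$ belongs to $L$ and,
therefore, $\omega\in\cZ*\nu$. Hence each $\omega\in L$ is recurrent.
\end{proof}

Recurrence has the following consequence, on which all our results rest.

\begin{theorem}\label{tr-main}
Let $\omega\in\cZ$ be recurrent.
\begin{itemize}
\item[(1)] If $A\subset\cT$ is an antichain, then $\omega(A^{\{m\}})=0$ for all
  but finitely many $m\in\N$.
\item[(2)] If a scalar function $c$ on $\cT$ satisfies
  $\sup_{s\in\cT}\sum_{t\preceq s}|c(t)|^2<\infty$, then
  \begin{equation*}
    \lim_{m\to\infty}\int c(\{m\}\cup s)\,d\omega(s)=0\,.
  \end{equation*}
\end{itemize}
\end{theorem}

\begin{proof}
For (1) assume that $I:=\{m\mid\omega(A^{\{m\}})=1\}$ is infinite. Then the set
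$\{\{m\}\mid m\in I\}$ meets each $\cT_N$, and so it has measure one for some
$\mu\in\cZ$. For $\nu:=\mu*\omega$ we get from \eqref{tr-conv} that
\begin{equation*}
  \nu(A)=1\,.
\end{equation*}
Choose $\lambda\in\cZ$ with $\lambda*\nu=\omega$ and fix $m\in I$. Then
$(\lambda*\nu)(A^{\{m\}})=1$. Since also $\lambda(\cT_m)=1$, there is some
$s\in\cT_m$ with
\begin{equation*}
  \nu\big(A^{\{m\}\cup s}\big)=\nu\big((A^{\{m\}})^s\big)=1\,.
\end{equation*}
Consequently we find some $t\in A\cap A^{\{m\}\cup s}$. Both $t$ and
$\{m\}\cup s\cup t$ belong to $A$, and the first set is a proper tail of the
second. This is impossible for an antichain.

For (2) let $\eps>0$ and $A:=\{|c|>\eps\}$. By assumption there is some
$p\in\N$ such that each $s\in\cT$ has at most $p$ tails in $A$. The elements of
$A$ with exactly $j$ tails in $A$ form an antichain. Hence $A$ is a union of $p$
antichains, and (1) gives $\omega(A^{\{m\}})=0$ for all large $m$. For these $m$
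the set $\cT_m\setminus A^{\{m\}}$ has measure one, and
$|c(\{m\}\cup s)|\le\eps$ for all $s$ in it. Now \eqref{pl-int} implies the
assertion.
\end{proof}

\begin{example}\label{tr-ex}
For $N\in\N$ let
\begin{equation}\label{tr-AN}
  A_N:=\big\{\{m\}\cup s\;\big|\;1\le m\le N\,,\ s\in\cT_N\big\}\,.
\end{equation}
This is an antichain, since all proper tails of its elements lie in $\cT_N$. We
have $\omega(A_N^{\{m\}})=1$ for all $m\le N$ and all $\omega\in\cZ$. Thus the
number of exceptional $m$ in Theorem~\ref{tr-main}~(1) has no bound independent
of $A$. This will give surjectivity below.

Recurrence cannot be dropped from the theorem. Indeed, the sets with two
elements form an antichain $A$, and $\omega(A^{\{m\}})=1$ for all $m$ if
$\omega\in\cZ$ is concentrated on the singletons.
\end{example}

\subsection{Operators onto $c_0$}

In a metric space $(Y,d)$ we call a countable family of points $y_j\in Y$ and
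radii $r_j>0$ {\it separated} if
\begin{equation*}
  \sum_jr_j\le\tfrac12\qquad\text{and}\qquad
  d(y_i,y_j)\ge r_i+r_j\quad\text{for } i\ne j\,.
\end{equation*}

\begin{theorem}\label{crit}
Let $X$ be a real or complex Banach space, let $(Y,d)$ be a non-empty metric
space without isolated points, and let $\ph_{k,y}\in X^*$ be given for $k\in\N$
and $y\in Y$. Assume the following.
\begin{itemize}
\item[\rm(A1)] For each $k$ the map $y\mapsto\ph_{k,y}$ is norm continuous.
\item[\rm(A2)] For all $y\in Y$ and $f\in X$ we have
  $\sum_k|\df{\ph_{k,y}}{f}|^2\le\|f\|^2$.
\item[\rm(A3)] There are $\gamma>0$ and infinite sets $\Lambda(y,r)\subset\N$,
  for $y\in Y$ and $r>0$, such that for each separated family $(y_j,r_j)$, all
  $k_j\in\Lambda(y_j,r_j)$, and all scalars $|a_j|\le1$ there is some $f\in X$
  with
  \begin{equation*}
    \|f\|\le\gamma\qquad\text{and}\qquad
    |\df{\ph_{k_j,y_j}}{f}-a_j|\le\tfrac12\quad\text{for all } j\,.
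  \end{equation*}
\end{itemize}
Then there is an operator from $X$ onto $c_0$.
\end{theorem}
\noindent
Notice that (A1) requires no uniformity in $k$ and that the families in (A3)
may be infinite.

\begin{proof}
We first attach a functional to each $s\in\cT$, by induction on the number of
elements of $s$. We start with any $y_\emptyset\in Y$, with $k_\emptyset=0$, and
with $\rho_\emptyset=1$. Let $y_s$, $k_s$, $\rho_s$ be defined for some
$s\in\cT\cup\{\emptyset\}$. Since $y_s$ is not isolated, there are points
$z_m\in Y$ whose distances $d_m:=d(z_m,y_s)$ satisfy
\begin{equation*}
  0<d_1\le\tfrac12\rho_s\qquad\text{and}\qquad 0<d_{m+1}\le\tfrac14d_m\,.
\end{equation*}
For each successor $t=\{m\}\cup s$ we set
\begin{equation*}
  y_t:=z_m\,,\qquad r_t:=\min\big\{\tfrac14d_m,\,4^{-\max t}\big\}\,.
\end{equation*}
Then we choose $k_t\in\Lambda(y_t,r_t)$ with $k_t>k_s$ and put
$\ph_t:=\ph_{k_t,y_t}$. Finally, (A1) provides some $\rho_t\in(0,r_t]$ with
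\begin{equation}\label{crit-1}
  \|\ph_{k_t,y}-\ph_t\|\le r_t\qquad\text{if}\quad d(y,y_t)\le\rho_t\,.
\end{equation}
Exactly $2^{j-1}$ sets have maximum $j$, and so
\begin{equation}\label{crit-2}
  \sum_{t\in\cT}r_t\le\sum_{j=1}^\infty2^{j-1}4^{-j}=\tfrac12\,.
\end{equation}
For different successors $t$, $t'$ of $s$ the construction gives
\begin{equation}\label{crit-3}
  d(y_t,y_s)+r_t\le\rho_s\qquad\text{and}\qquad d(y_t,y_{t'})\ge r_t+r_{t'}\,.
\end{equation}
Iterating the first inequality we obtain
\begin{equation}\label{crit-4}
  d(y_s,y_t)+r_s\le\rho_t\le r_t\qquad\text{if $t$ is a proper tail of $s$.}
\end{equation}

Let now $s$, $s'$ be different elements of an antichain. Their longest common
tail (or $\emptyset$ if there is none) has different successors $t\preceq s$
and $t'\preceq s'$. By \eqref{crit-3} and \eqref{crit-4},
\begin{equation*}
  d(y_s,y_{s'})\ge r_t+r_{t'}-(r_t-r_s)-(r_{t'}-r_{s'})=r_s+r_{s'}\,.
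\end{equation*}
With \eqref{crit-2} we conclude that
\begin{equation}\label{crit-5}
  (y_s,r_s)_{s\in A}\quad\text{is separated for each antichain } A\,.
\end{equation}
On the other hand, for fixed $s$ the numbers $k_t$ with $t\preceq s$ are
pairwise different. Thus (A2), \eqref{crit-1}, \eqref{crit-2}, and
\eqref{crit-4} imply for all $f\in X$ that
\begin{equation}\label{crit-6}
  \Big(\sum_{t\preceq s}|\df{\ph_t}{f}|^2\Big)^{1/2}\le
  \Big(\sum_{t\preceq s}|\df{\ph_{k_t,y_s}}{f}|^2\Big)^{1/2}
  +\sum_{t\preceq s}r_t\|f\|\le\tfrac32\|f\|\,.
\end{equation}

We take a recurrent measure $\omega$ from Proposition~\ref{tr-rec} and define
\begin{equation*}
  \df{\psi_m}{f}:=\int\df{\ph_{\{m\}\cup s}}{f}\,d\omega(s)\,,\qquad
  Qf:=\big(\df{\psi_m}{f}\big)_{m\in\N}\,.
\end{equation*}
By (A2) we have $\|\psi_m\|\le1$. By \eqref{crit-6} and
Theorem~\ref{tr-main}~(2) we have $Qf\in c_0$ for all $f\in X$.

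It remains to show that $Q$ is onto. Let $b_1,\dots,b_N$ be scalars and choose
$|a_m|=1$ with $a_mb_m=|b_m|$. By \eqref{crit-5} we can apply (A3) to the
antichain $A_N$ from \eqref{tr-AN}, where we prescribe the value $a_m$ at
$\{m\}\cup s$. This gives some $f\in X$ with $\|f\|\le\gamma$ and
\begin{equation*}
  |\df{\ph_{\{m\}\cup s}}{f}-a_m|\le\tfrac12
  \qquad\text{for all}\quad m\le N\,,\ s\in\cT_N\,.
\end{equation*}
Since $\omega(\cT_N)=1$, we get $|\df{\psi_m}{f}-a_m|\le\frac12$ for $m\le N$
from \eqref{pl-int}. Hence
\begin{equation*}
  \gamma\,\Big\|\sum_{m=1}^Nb_m\psi_m\Big\|\ge
  \Big|\sum_{m=1}^Nb_m\df{\psi_m}{f}\Big|\ge\frac12\sum_{m=1}^N|b_m|\,.
\end{equation*}
Therefore $Q^*:\ell_1\to X^*$ is bounded below, which means that $Q$ is
surjective.
\end{proof}

\section{Applications}
\label{app}

We now verify (A1)--(A3) for three kinds of function spaces. All of them are
dual spaces, since their closed unit balls are compact for pointwise
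convergence. Thus, by Proposition~\ref{pl-gr}, an operator onto $c_0$ excludes
both the Grothendieck property and property (V).

\subsection{Sobolev functions}

\begin{theorem}\label{sob}
Let $n\ge2$, let $\Omega\subset\R^n$ be open and non-empty, and let $l\in\N$.
Then there is an operator from $W^{l,\infty}(\Omega)$ onto $c_0$. In particular,
$W^{l,\infty}(\Omega)$ is not a Grothendieck space.
\end{theorem}
\noindent
The restriction $n\ge2$ is necessary, because $W^{l,\infty}(0,1)$ is isomorphic
to $\R^l\times L^\infty(0,1)$.

\begin{proof}
After a translation and a dilation we can assume that
$(-1,2)\times B_2(0)\subset\Omega$, where $B_2(0)\subset\R^{n-1}$. Let
$Y:=B_1(0)\subset\R^{n-1}$, which has no isolated points since $n\ge2$, and let
\begin{equation*}
  \df{\ph_{k,y}}{f}:=\int e_k\,\partial_1^lf\,d\dens_y\,.
\end{equation*}
Then (A2) follows from Proposition~\ref{pl-dens}~(3).

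For (A1) we set $g:=\partial_1^{l-1}f$ and apply Proposition~\ref{pl-dens}~(2)
to $h=e_kg$, which vanishes at both ends of $S_y$. Together with
Proposition~\ref{pl-dens}~(1) this gives
\begin{equation*}
  \df{\ph_{k,y}}{f}=-\int e_k'\,g\,d\dens_y=-\int_0^1e_k'(x_1)\,g(x_1,y)\,dx_1\,.
\end{equation*}
On the convex set $(-1,2)\times B_2(0)$ the function $g$ has Lipschitz constant
at most $\sqrt n\,\|f\|$. Hence
$\|\ph_{k,y}-\ph_{k,y'}\|\le\sqrt n\,\|e_k'\|_\infty|y-y'|$.

For (A3) let $\Lambda(y,r):=\{k\in\N\mid k\ge1/r\}$. We fix
$\chi\in C_c^\infty(-1,2)$ with $\chi=1$ near $[0,1]$ and
$\eta\in C_c^\infty(B_1(0))$ with $\eta(0)=1$. For $y_j$, $r_j$, $k_j$, $a_j$ as
in (A3) we define
\begin{equation*}
  f_j(x_1,y):=\frac{\sqrt2}{(2\pi k_j)^l}\,
  \sin\Big(2\pi k_jx_1-\frac{l\pi}2\Big)\,\chi(x_1)\,\eta\big(k_j(y-y_j)\big)\,.
\end{equation*}
The derivatives of $f_j$ up to order $l$ are bounded by a constant $\gamma$ that
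depends only on $l$, $\chi$, $\eta$. The supports of the $f_j$ lie in the
pairwise disjoint open sets $\R\times B_{r_j}(y_j)$. Thus, for $|\alpha|\le l$,
the series $\sum_ja_j\partial^\alpha f_j$ converges pointwise with partial sums
bounded by $\gamma$ and, hence, in the sense of distributions. Consequently
$f:=\sum_ja_jf_j$ belongs to $W^{l,\infty}(\Omega)$ with $\|f\|\le\gamma$. We
have $f=a_jf_j$ near $S_{y_j}$ and $\partial_1^lf_j=e_{k_j}$ on $S_{y_j}$.
Therefore $\df{\ph_{k_j,y_j}}{f}=a_j$ by Proposition~\ref{pl-dens}~(1), and
Theorem~\ref{crit} applies.
\end{proof}

\begin{remark}
The coordinates of the quotient map have the form
\begin{equation*}
  \df{\psi_m}{f}=\int\partial_1^lf\,d\nu_m\,,
\end{equation*}
where $\nu_m\in L^\infty(\Omega)^*$ is the weak$^*$ limit, in $s$ along $\omega$,
of the measures $e_{k_t}\dens_{y_t}$ with $t=\{m\}\cup s$. Since
$y_t\to y_\emptyset$ as $\max t\to\infty$, all $\nu_m$ vanish outside each
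neighborhood of the single segment $S_{y_\emptyset}$. They tend to zero on every
derivative $\partial_1^lf$. Nevertheless, no subsequence of $(\nu_m)$ converges
weakly$^*$ on all of $L^\infty(\Omega)$. Otherwise it would converge weakly by
Grothendieck's theorem, and so would a subsequence of $(\psi_m)$.
\end{remark}

\subsection{Lipschitz functions}

On a metric space we replace the density integral by the derivative of the
restriction to a line.

\begin{theorem}\label{lip}
Let $C\subset\R$ be closed with $\cL^1(C)>0$, let $(Y,d)$ be a non-empty metric
space without isolated points, and let the metric space $M$ contain a
bi-Lipschitz copy of $C\times Y$. Then there is an operator from $\Lip_0(M)$
onto $c_0$. In particular, $\Lip_0(M)$ is not a Grothendieck space.
\end{theorem}
\noindent
Here $C\times Y$ carries the sum of the two metrics. Since $\ell_\infty$ is a
Grothendieck space, the theorem strengthens the result of \cite{kk} quoted in
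the introduction. It applies to all Riemannian manifolds of dimension at least
two. It also applies to the Heisenberg group, whose vertical planes are
bi-Lipschitz equivalent to $\R\times(\R,|\cdot|^{1/2})$.

\begin{proof}
Every real Lipschitz function on a subset of $M$ extends to $M$ by McShane's
theorem, and the choice of the base point does not matter. Thus we can assume
that $M=C\times Y$. By Lebesgue's density theorem we can also assume, after
passing to a subset of $C$ and an affine change of variable, that
\begin{equation*}
  \{0,1\}\subset C\subset[0,1]\qquad\text{and}\qquad
  \cL^1([0,1]\setminus C)\le\tfrac18\,.
\end{equation*}
For $f\in\Lip_0(M)$ and $y\in Y$ let $f^y$ be the extension of $f(\cdot,y)$ to
$[0,1]$ that is affine on the closure of each gap of $C$. Then $f^y$ has
Lipschitz constant at most $\|f\|$, and $|f^y-f^{y'}|\le\|f\|\,d(y,y')$ on
$[0,1]$. We set
\begin{equation*}
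  \df{\ph_{k,y}}{f}:=\int_0^1e_k\,(f^y)'\,dx_1=-\int_0^1e_k'\,f^y\,dx_1\,.
\end{equation*}
The first integral gives (A2) by Bessel's inequality and the second gives (A1).

For (A3) we take again $\Lambda(y,r)=\{k\in\N\mid k\ge1/r\}$ and consider
\begin{equation*}
  f(x_1,y):=-\sum_ja_j\,\frac{\sqrt2}{2\pi k_j}\,\cos(2\pi k_jx_1)\,
  \max\big\{0,\,1-k_j\,d(y,y_j)\big\}\,.
\end{equation*}
For each $y$ at most one term is non-zero. Each term has Lipschitz constant at
most $\sqrt2$ in $x_1$ and at most $\frac14$ in $y$. Hence $f$ has Lipschitz
constant at most $\sqrt2$. Subtracting its value at the base point changes none
of the integrals above. The functions $(f^{y_j})'$ and $a_je_{k_j}$ agree
almost everywhere on $C$, and both are bounded by $\sqrt2$. Therefore
\begin{equation*}
  |\df{\ph_{k_j,y_j}}{f}-a_j|\le
  \int_{[0,1]\setminus C}|e_{k_j}|\,\big|(f^{y_j})'-a_je_{k_j}\big|\,dx_1
  \le4\cdot\tfrac18=\tfrac12\,,
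\end{equation*}
and the assertion follows from Theorem~\ref{crit}.
\end{proof}

This settles the problem from \cite{gk}.

\begin{corollary}
Let $E$ be a real Banach space. Then $\Lip_0(E)$ is a Grothendieck space if and
only if $\dim E\le1$.
\end{corollary}
\noindent
Candido, C\'uth \& Doucha \cite{ccd} proved that $\Lip_0(\mathbb Z^n)$ is
isomorphic to $\Lip_0(\R^n)$. Thus also $\Lip_0(\mathbb Z^n)$ fails the
Grothendieck property for $n\ge2$.

\begin{proof}
If $\dim E\ge2$, then $E$ contains a bi-Lipschitz copy of $[0,1]\times[0,1]$.
Otherwise $\Lip_0(E)$ is trivial or isometric to $L^\infty(\R)$.
\end{proof}

\subsection{Bounded holomorphic functions}

Let $D\subset\C^n$ be a bounded domain that is {\it balanced}, i.e.\
$\zeta D\subset D$ for all $\zeta\in\C$ with $|\zeta|\le1$. The role of the
segments is now taken by the circles $\T y$, and the Fourier coefficients along
them are the homogeneous parts of the Taylor series. We measure the distance of
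circles by the pseudometric
\begin{equation*}
  d(z,w):=\min_{\zeta\in\T}|z-\zeta w|\,.
\end{equation*}
Let $\Gamma$ be the set of all $y\in\overline D$ for which there is a
homogeneous polynomial $P_y$ of positive degree with
\begin{equation}\label{hol-peak}
  P_y(y)=1\qquad\text{and}\qquad|P_y|<1\quad\text{on }\overline D\setminus\T y\,.
\end{equation}
Clearly $\T\Gamma=\Gamma$. To have at most one point on each circle we set
\begin{equation*}
  Y:=\{y\in\Gamma\mid\text{the first coordinate of $y$ is real and positive}\}\,.
\end{equation*}

\begin{proposition}\label{hol-Y}
Let $n\ge2$ and let $D\subset\C^n$ be a bounded balanced domain. Then $d$ is a
metric on $Y$ that induces the Euclidean topology, and $Y$ is non-empty and has
no isolated points.
\end{proposition}
\noindent
For the two main examples suitable polynomials are explicit. On the ball we can
take $P_y(z)=(z|y)$ for $|y|=1$, and on the polydisc $P_y(z)=\frac1n(z|y)$ for
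$y\in\T^n$.

\begin{proof}
Different points of $Y$ lie on different circles, so $d$ is a metric on $Y$. If
$y^j,y\in Y$ and $\zeta_jy^j\to y$ with $\zeta_j\in\T$, then the first
coordinates show that $\zeta_j\to1$. Hence $d$ induces the Euclidean topology.

Next we claim that
\begin{equation}\label{hol-bd}
  \sup_\Gamma|R|=\max_{\overline D}|R|
\end{equation}
for each homogeneous polynomial $R$ of degree $\kappa\ge1$. For $\eps>0$ let $y$
be a maximizer of $q(z):=|R(z)|^2+\eps|z|^{2\kappa}$ on $\overline D$. Then
$y\ne0$ and we set
\begin{equation*}
  P(z):=\frac{R(z)\overline{R(y)}+\eps\,(z|y)^\kappa}{q(y)}\,.
\end{equation*}
We have $P(y)=1$, and two applications of the Cauchy-Schwarz inequality give
\begin{equation*}
  |P(z)|\le\frac{|R(z)||R(y)|+\eps|z|^\kappa|y|^\kappa}{q(y)}
  \le\sqrt{\frac{q(z)}{q(y)}}\le1\qquad\text{on }\overline D\,.
\end{equation*}
The first inequality is strict unless $z=\zeta y$ for some $\zeta\in\C$, and in
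that case $|P(z)|=|\zeta|^\kappa$. Thus $y\in\Gamma$. Moreover
$|R(y)|^2\ge\max_{\overline D}|R|^2-\eps\max_{\overline D}|z|^{2\kappa}$, and
\eqref{hol-bd} follows as $\eps\to0$. Taking the first coordinate for $R$ we see
that $Y\ne\emptyset$.

Assume now that $y\in Y$ is isolated in $Y$. Each circle in $\Gamma$ that is
close to $\T y$ meets $Y$. Hence there is some $r>0$ with $d(z,y)\ge r$ for all
$z\in\Gamma\setminus\T y$. By \eqref{hol-peak} and compactness we find
$\theta\in(0,1)$ with $|P_y|\le\theta$ on $\Gamma\setminus\T y$. Since $n\ge2$,
there is a linear form $\ell\ne0$ with $\ell(y)=0$. Then \eqref{hol-bd} gives
\begin{equation*}
  \max_{\overline D}|\ell P_y^j|\le\theta^j\max_{\overline D}|\ell|
  \qquad\text{for all } j\in\N\,.
\end{equation*}
Therefore $\ell$ vanishes on the open set $\{z\in D\mid|P_y(z)|>\theta\}$. This
set is non-empty because $y\in\overline D$, and we have a contradiction.
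\end{proof}

\begin{theorem}\label{hol}
Let $n\ge2$ and let $D\subset\C^n$ be a bounded balanced domain. Then there is
an operator from $H^\infty(D)$ onto $c_0$. In particular, $H^\infty(\B_n)$ and
$H^\infty(\D^n)$ are not Grothendieck spaces.
\end{theorem}

\begin{proof}
We apply Theorem~\ref{crit} with the space $(Y,d)$ from
Proposition~\ref{hol-Y}. For $f\in H^\infty(D)$ let $f_{[k]}$ be the homogeneous
part of degree $k$ of its Taylor series at the origin, and set
\begin{equation*}
  \df{\ph_{k,y}}{f}:=f_{[k]}(y)\,.
\end{equation*}
For $z\in D$ the function $\zeta\mapsto f(\zeta z)$ is holomorphic near the
closed unit disc. Hence
\begin{equation}\label{hol-f}
  f_{[k]}(z)=\frac1{2\pi}\int_0^{2\pi}f(e^{i\tau}z)\,e^{-ik\tau}\,d\tau
  \qquad\text{and}\qquad\sum_k|f_{[k]}(z)|^2\le\|f\|^2\,.
\end{equation}
The inequality extends to $z\in\overline D$ by continuity of the partial sums,
which gives (A2). For fixed $k$, the polynomials $f_{[k]}$ with $\|f\|\le1$ form
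a bounded subset of a finite dimensional space. Thus they are equicontinuous on
$\overline D$ and (A1) follows.

For each $y\in Y$ we fix a polynomial $P_y$ as in \eqref{hol-peak} and denote
its degree by $\kappa_y$. Let $\Lambda(y,r)$ consist of the numbers $p\kappa_y$
with $p\in\N$ such that
\begin{equation*}
  |P_y(z)|^p\le r\qquad\text{for all } z\in\overline D\text{ with } d(z,y)\ge r\,.
\end{equation*}
By compactness this holds for all large $p$. Let now $y_j$, $r_j$, $k_j$, $a_j$
be as in (A3) and let $g_j$ be the power of $P_{y_j}$ of degree $k_j$. Each
$z\in\overline D$ satisfies $d(z,y_j)<r_j$ for at most one $j$. Consequently
\begin{equation*}
  \sum_j|g_j(z)|\le1+\sum_jr_j\le\tfrac32\qquad\text{on }\overline D\,.
\end{equation*}
By Montel's theorem $f:=\sum_ja_jg_j$ is holomorphic on $D$, and
$\|f\|\le\frac32$. From \eqref{hol-f} and dominated convergence we get
\begin{equation*}
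  f_{[k]}=\sum_{j:\,k_j=k}a_jg_j\qquad\text{on } D\,.
\end{equation*}
The terms of this series lie in a finite dimensional space of polynomials. Thus
it converges coefficientwise and the identity holds on $\overline D$. Since
$g_i(y_i)=1$ and $|g_j(y_i)|\le r_j$ for $j\ne i$, we obtain
\begin{equation*}
  |\df{\ph_{k_i,y_i}}{f}-a_i|\le\sum_{j\ne i}r_j\le\tfrac12\,.
\end{equation*}
This verifies (A3) with $\gamma=\frac32$.
\end{proof}

Finally we transfer the result from the ball to domains without symmetry.

\begin{corollary}\label{spc}
Let $n\ge2$ and let $D\subset\C^n$ be a bounded strongly pseudoconvex domain
with $C^2$-boundary. Then there is an operator from $H^\infty(D)$ onto $c_0$.
\end{corollary}
\noindent
The proof uses the theorem of Deng, Guan \& Zhang \cite{dgz} (cf.\ also
Diederich, Forn\ae ss \& Wold \cite{dfw}) that the squeezing function of such a
domain tends to one at the boundary. This means that, for each sequence
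$z_j\in D$ converging to a boundary point, there are injective holomorphic maps
$\Phi_j:D\to\B_n$ and numbers $\sigma_j\to1$ with
\begin{equation}\label{spc-sq}
  \Phi_j(z_j)=0\qquad\text{and}\qquad\sigma_j\B_n\subset\Phi_j(D)\,.
\end{equation}

\begin{proof}
By Theorem~\ref{hol} it suffices to map $H^\infty(D)$ onto $H^\infty(\B_n)$.
After a dilation we have $D\subset\B_n$ and there is some
$p\in\partial D\cap\partial\B_n$. The function $h(z):=\frac12(1+(z|p))$
satisfies $h(p)=1$ and $|h|<1$ on $\overline{\B_n}\setminus\{p\}$. On $D$ we
have $|1-h|\le1$ and $\operatorname{Re}(1-h)>0$.

Take $z_j\to p$ and $\Phi_j$ as in \eqref{spc-sq}, and let
$\Psi_j:\sigma_j\B_n\to D$ be the inverse maps. If $\Psi$ is a locally uniform
limit of a subsequence of $(\Psi_j)$, then $\Psi(0)=p$, and the maximum
principle for $h\circ\Psi$ gives $\Psi\equiv p$. Thus, by Montel's theorem,
$\Psi_j\to p$ locally uniformly on $\B_n$.

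We construct neighborhoods $U_1\supset U_2\supset\dots$ of $p$ and functions
$u_i\in H^\infty(D)$, starting with $U_1=B_1(p)$. Given $U_i$, choose $m_i\in\N$
with $|h|^{m_i}\le2^{-i}$ on $D\setminus U_i$. Then choose $j_i$ so large that
$\sigma_{j_i}>\frac i{i+1}$, that the compact set
\begin{equation*}
  K_i:=\Psi_{j_i}\big(\tfrac i{i+1}\overline{\B_n}\big)\subset D
\end{equation*}
lies in $U_i$, and that $|h^{m_i}-1|<\frac1i$ on $K_i$. For sufficiently small
$\eps_i>0$ the function $u_i:=h^{m_i}(1-h)^{\eps_i}$, defined with the principal
branch, still satisfies $|u_i-1|<\frac1i$ on $K_i$. Since $u_1,\dots,u_i$ tend
to zero at $p$, there is a neighborhood $U_{i+1}\subset U_i\setminus K_i$ of $p$
with $\sum_{k\le i}|u_k|\le2^{-i}$ on $D\cap U_{i+1}$.

We have $|u_i|\le1$ on $D$ and $|u_i|\le2^{-i}$ outside
$U_i\setminus U_{i+1}$. Together with the choice of the $U_i$ this gives
\begin{equation}\label{spc-u}
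  \sum_i|u_i|\le2\quad\text{on } D\,,\qquad
  \sum_{k\ne i}|u_k|\le3\cdot2^{-i}\quad\text{on } K_i\,.
\end{equation}
For $f\in H^\infty(D)$ and $w\in\B_n$ let
\begin{equation*}
  (Tf)(w):=\int_\N f\big(\Psi_{j_i}(w)\big)\,d\vartheta(i)\,,
\end{equation*}
where the integrand is defined for all large $i$. By Montel's theorem, $T$ is an
operator from $H^\infty(D)$ to $H^\infty(\B_n)$. Given $g\in H^\infty(\B_n)$, we
set $f:=\sum_iu_i\,(g\circ\Phi_{j_i})$. By \eqref{spc-u} we have
$f\in H^\infty(D)$ and $f\circ\Psi_{j_i}\to g$ pointwise on $\B_n$. Hence $Tf=g$
and $T$ is onto.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ak}
F.~Albiac, N.~J.~Kalton.
{\it Topics in Banach Space Theory.}
Springer, New York, 2006.

\bibitem{bks}
C.~Bargetz, J.~K\k{a}kol, D.~Sobota.
Continuous operators from spaces of Lipschitz functions.
{\it Results Math.} 80 (2025).

\bibitem{bbh}
V.~Bergelson, A.~Blass, N.~Hindman.
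Partition theorems for spaces of variable words.
{\it Proc. London Math. Soc.} 68 (1994), 449--476.

\bibitem{bourgain}
J.~Bourgain.
$H^\infty$ is a Grothendieck space.
{\it Studia Math.} 75 (1983), 193--216.

\bibitem{ccd}
L.~Candido, M.~C\'uth, M.~Doucha.
Isomorphisms between spaces of Lipschitz functions.
{\it J. Funct. Anal.} 277 (2019), 2697--2727.

\bibitem{ckk}
M.~C\'uth, O.~F.~K.~Kalenda, P.~Kaplick\'y.
Finitely additive measures and complementability of Lipschitz-free spaces.
{\it Israel J. Math.} 230 (2019), 409--442.

\bibitem{dgz}
F.~Deng, Q.~Guan, L.~Zhang.
Properties of squeezing functions and global transformations of bounded domains.
{\it Trans. Amer. Math. Soc.} 368 (2016), 2679--2696.

\bibitem{dfw}
K.~Diederich, J.~E.~Forn\ae ss, E.~F.~Wold.
Exposing points on the boundary of a strictly pseudoconvex or a locally
convexifiable domain of finite 1-type.
{\it J. Geom. Anal.} 24 (2014), 2124--2134.

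\bibitem{gk}
M.~Gonz\'alez, T.~Kania.
Grothendieck spaces: the landscape and perspectives.
{\it Jpn. J. Math.} 16 (2021), 247--313.

\bibitem{groth}
A.~Grothendieck.
Sur les applications lin\'eaires faiblement compactes d'espaces du type $C(K)$.
{\it Canad. J. Math.} 5 (1953), 129--173.

\bibitem{hs}
N.~Hindman, D.~Strauss.
{\it Algebra in the Stone-\v{C}ech Compactification.}
2nd ed., de Gruyter, Berlin, 2012.

\bibitem{kk}
T.~Kania, J.~K\k{a}kol.
Kwapie\'n's property (K) in Lipschitz-free spaces.
Preprint, arXiv:2610.36194, 2026.

\bibitem{pfitzner}
H.~Pfitzner.
Weak compactness in the dual of a $C^*$-algebra is determined commutatively.
{\it Math. Ann.} 298 (1994), 349--371.

\bibitem{saccone}
S.~F.~Saccone.
The Pe\l czy\'nski property for tight subspaces.
{\it J. Funct. Anal.} 148 (1997), 86--116.

\bibitem{schuricht}
F.~Schuricht.
Density measures and applications.
Preprint, arXiv, April 2026.

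\end{thebibliography}

\end{document}
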